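\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amscd,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\f}{\mathbf f}\newcommand{\g}{\mathbf g}\newcommand{\h}{\mathbf h}
\newcommand{\tg}{\breve{\mathbf g}}\newcommand{\tth}{\breve{\mathbf h}}
\newcommand{\bA}{\mathbb A}\newcommand{\bU}{\mathbb U}\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}\newcommand{\bT}{\mathbb T}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}
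\newcommand{\cN}{\mathcal N}\newcommand{\cV}{\mathcal V}
\newcommand{\Lp}{\mathscr L_p}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ES}{ES}\DeclareMathOperator{\es}{es}

\begin{document}

\title{Diagonal classes over universal deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the reciprocity law for $p$-adic families of diagonal cycles to triples of modular forms of which only one is ordinary. The other two may vary over their full deformation spaces. The single class of the three-variable theory is replaced by a homomorphism from a local Galois cohomology group of rank four to global cohomology. Its composite with localisation at $p$ is multiplication by the triple product $p$-adic $L$-function.

\medskip\noindent
\textbf{\emph{R\'esum\'e.}} Nous \'etendons la loi de r\'eciprocit\'e des cycles diagonaux aux triplets de formes modulaires dont une seule est ordinaire, les deux autres parcourant leurs espaces de d\'eformations universels.
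\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The aim of this article is to remove two of the three ordinarity hypotheses from the reciprocity law for diagonal cycles. Darmon and Rotger \cite[Theorem 5.1]{DR3}, and Bertolini, Seveso and Venerucci \cite{BSV}, attach to three Hida families a global class whose Perrin-Riou regulator is the $\f$-dominant triple product $p$-adic $L$-function. Loeffler \cite{Lo} observed that this $L$-function still makes sense when $\g$ and $\h$ run over universal deformation spaces. On this larger space there is no rank one subquotient to which a regulator could be applied, so the reciprocity law has to take another form.

Let $p$ be an odd prime and $R$ a complete noetherian local ring with finite residue field of characteristic $p$. Let $\f,\g,\h$ be cuspidal $p$-adic eigenforms over $R$, residually absolutely irreducible, such that the weight of $\f$ is the sum of the other two. Suppose that $\f$ is ordinary and, for this introduction, $p$-distinguished. \emph{Nothing is assumed about $\g$ and $\h$ at $p$.} Put
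\[
\bV=V_\f\otimes V_\g^*\otimes V_\h^*,\qquad \bV^-=V_\f^-\otimes V_\g^*\otimes V_\h^*,
\]
where $V_\f^-$ is the unramified quotient of $V_\f$ at $p$. A choice of test vectors gives a $p$-adic $L$-function $\Lp\in R$. Our main result, Theorem \ref{main2}, provides an $R$-linear map
\[
\kappa:H^1(\Q_p,\bV^-)\longrightarrow H^1(\Q,\bV)\qquad\text{such that}\qquad \res_p^-\circ\,\kappa=\Lp\cdot\mathrm{id}.
\]
Theorem \ref{main1} is a version with no residual hypothesis on $\f$.

In the universal case, $R$ is finite over the completed tensor product of the full Hecke algebras of $\g$ and $\h$. Under the hypotheses of B\"ockle and Emerton recalled in \cite[\S3]{Lo}, these are universal deformation rings in three variables each. One of the six variables does not affect $\bV$, which leaves five, against three in \cite{DR3}. When $R$ is a domain and $\Lp\ne0$, the image of $\kappa$ contains four independent classes. Four is the rank that the Euler characteristic formula predicts for the whole global cohomology group. The identity is integral and holds at every point, whether supercuspidal, of weight one, or non-classical. On the locus where $\g$ and $\h$ are ordinary, its restriction to one line gives a reciprocity law of the form proved in \cite{DR3}.

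The article is organised as follows. Section \ref{s1} collects background and two lemmas on $(\varphi,\Gamma)$-modules. In \S\ref{s2} we turn a local cohomology class into a tensor in the completed cohomology of two modular curves, and restrict that tensor to the diagonal. This uses the theorem of Colmez and Wang \cite{CW} on the Kirillov model of completed cohomology, which refines Emerton's local-global compatibility \cite{Em} and is our one deep input. In \S\ref{s3} we compute the resulting cup product on the Igusa tower, and \S\ref{s4} deduces the reciprocity law.

It may help to compare this with earlier work. Beyond the ordinary case, the logarithm of the diagonal class has been computed at individual balanced classical points: by Huang \cite{Hu} for points of finite slope families, and by Marannino \cite{Ma} for supercuspidal $g$ and $h$ (see also \cite{HKM}). Marannino raises the question of interpolating the classes in infinite slope. The four classes attached in \cite{DR2} to the ordinary stabilisations of two weight one forms are a precursor of $\kappa$. Kato's Euler system was extended to universal deformation rings in \cite{Na} and \cite{CW}. Unlike the proof in \cite{DR3}, our reciprocity computation takes place modulo $p^r$ and uses no $p$-adic Gross--Zagier formula. It is closer in spirit to Fukaya's computation for Beilinson--Kato elements \cite{Fu}. We also borrow from Howe \cite{Ho2} the view of Hida's projector as a passage to unipotent coinvariants.

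The remaining ordinarity hypothesis is used to define both $\bV^-$ and $\Lp$. We do not treat $\f$ of positive slope.

\section{Background}\label{s1}

\subsection{Basic notations}
Fix $N\ge5$ prime to $p$, an embedding of $\bar\Q$ in $C=\mathbf C_p$, and a generator $\zeta$ of $\Z_p(1)$, which we also regard as an element of the tilt $C^\flat$. Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$, let $G_p=G_{\Q_p}$, and let $\varepsilon$ be the cyclotomic character. Put $H=\ker(\varepsilon|_{G_p})$ and $\Gamma=G_p/H=\{\sigma_a: a\in\Z_p^\times\}$.

All constructions are first made for a finite ring $R$, killed by $p^r$. They commute with change of $R$ and extend to complete $R$ by inverse limit. Accordingly $R$ is finite in \S\S\ref{s1}--\ref{s3}. Tensor products of two $R$-modules are over $R$, other tensor products are over $\Z_p$, and $V^*$ is the $R$-dual of $V$. Cohomology and $\Ext$ groups of locally profinite groups are taken in discrete modules.

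\subsection{Modular forms and Galois representations}
Let $\cV$ be Katz's ring of $p$-adic modular functions modulo $p^r$, regular at the cusps. These are functions of an elliptic curve $E$ with embeddings $i:\mu_N\to E$ and $j:\mu_{p^\infty}\to E$. We refer to \cite{Go,Ho1} for the following facts.

The $q$-expansion map $\cV\otimes P\to P[[q]]$ is injective for every $\Z/p^r$-module $P$. For $d\in\Z_p^\times$, let $s(d)$ be the operator induced by $j\mapsto dj$. A form $\phi\in\cV\otimes R$ has \emph{weight} $w:\Z_p^\times\to R^\times$ if $s(d)\phi=w(d)\phi$. It is \emph{depleted} if $U_p\phi=0$.

Let $F$ be the Frobenius $q\mapsto q^p$, and put $\cV_\infty=\varinjlim_F\cV$. For $\phi=\sum a_nq^n\in\cV_\infty$ and $U\subset\Q_p$ compact open, the series $\phi_U=\sum_{n\in U}a_nq^n$ again lies in $\cV_\infty$, and
\begin{equation}\label{diamond}
s(d)(\phi_U)=(s(d)\phi)_{d^{-2}U}.
\end{equation}
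The operator $U_p$ is locally finite on $\cV$. Hida's projector $e$ extends to $e:\cV_\infty\to e\cV$ by the rule $eF=U_p^{-1}e$. Then
\begin{equation}\label{ezero}
e(\phi_U)=e(\phi)\ \text{ if }0\in U,\qquad e(\phi_U)=0\ \text{ otherwise}.
\end{equation}

An \emph{eigenform} is a normalised cusp form that is an eigenvector for the $s(d)$ and for the Hecke and diamond operators away from $Np$. If it is residually absolutely irreducible, it has a Galois representation $V_\phi$, free of rank two over $R$, in which the arithmetic Frobenius at $\ell\nmid Np$ has trace $a_\ell(\phi)$.

\subsection{Towers of modular curves and Hida families}
Let $\tilde Y$ be the connected pro-curve over $\bar\Q$ classifying $(E,i)$ together with a basis $(e_1,e_2)$ of $T_pE$ of Weil pairing $\zeta$. Let $B\subset\mathrm{GL}_2(\Q_p)$ be generated by
\[
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad \diag(a,1),\quad s(d)=\diag(d,d^{-1}),\quad t=\diag(p,1),
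\]
for $b\in\Q_p$ and $a,d\in\Z_p^\times$. Put $\tau=n(1)$, $\cN=n(\Q_p)$ and $\cN_k=n(p^{-k}\Z_p)$. Define
\[
\cB=\{(\sigma,b)\in G_S\times B:\ \det b\in\varepsilon(\sigma)p^{\Z}\},
\]
and define $\cB_p$ in the same way using $G_p$. We write $\sigma$ for $(\sigma,\diag(\varepsilon(\sigma),1))$, and regard $n(b)$, $s(d)$, $t$ as elements with trivial first component.

With $G_\Q$ in place of $G_S$, this group acts on $\tilde Y$. The element $t$ sends $(E,i)$ to its quotient by $e_2\bmod p$. Let $\Delta$ be the maximal pro-$p$ quotient of $\pi_1(\tilde Y)$. It is free pro-$p$ with trivial centre, and the outer Galois action on it is unramified outside $Np$ \cite[XIII]{SGA}. We thus obtain an extension
\[
1\to\Delta\to\cG\to\cB\to1.
\]
The preimage $\Delta_0$ of $\cN_0$ is the pro-$p$ fundamental group of $\varprojlim Y_1(Np^n)_{\bar\Q}$, so it has cohomological dimension one. The $\Delta_0$-cohomology of a $\cG$-module carries commuting actions of $G_S$, of the $s(d)$, and of $U_p=\mathrm{cores}\circ t$. In particular
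\[
\cH:=H^1(\Delta_0,\Z/p^r(1))[U_p^{-1}]=e\varinjlim H^1_{\text{\'et}}(Y_1(Np^n)_{\bar\Q},\Z/p^r(1)),
\]
for the models that classify embeddings of $\mu_{Np^n}$.

By Hida theory \cite{Hi1,Hi2}, the Pontryagin duals of $\cH$ and $e\cV$ are finitely generated projective modules over $(\Z/p^r)[[\Z_p^\times]]$. Hence $\cH\otimes P$ and $e\cV\otimes P$ are $\Z_p^\times$-acyclic for every discrete module $P$. Moreover
\[
\cH_w=(\cH\otimes R)^{s(d)=w(d)d^{-2}},\qquad \cM_w=(e\cV\otimes R)^{s(d)=w(d)}
\]
are finite free $R$-modules, and their formation commutes with tensor products over $R$.

Fix an ordinary eigenform $\f$ of weight $w$, with $U_p\f=\alpha\f$ and $\alpha\in R^\times$. Let $V_\f(N)$ and $\cM_\f$ be the largest quotients of $\cH_w$ and $\cM_w$ on which $U_p$ and the operators away from $Np$ act as they do on $\f$.

\subsection{Families of $(\varphi,\Gamma)$-modules}
Consider the Witt vectors
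\[
A=W_r(C^\flat)\supset A^+=W_r(\mathcal O_{C^\flat})\supset A^{++}=W_r(\mathfrak m_{C^\flat}),
\]
and put $A^-=A/A^{++}$ and $T=[\zeta]-1$. For a finite $R[G_p]$-module $V$, set
\[
D(V)=(V\otimes A)^H,\quad D^{++}(V)=(V\otimes A^{++})^H,\quad M(V)=D(V)/D^{++}(V).
\]
By almost purity \cite{Sc}, these three functors are exact, and $V\otimes A^-$ is $H$-acyclic with invariants $M(V)$. In particular the three modules are $R$-flat when $V$ is free.

Let $\bU=(R\otimes W_r(\bar{\mathbf F}_p))^{\varphi=\alpha}$. This is the unramified line on which Frobenius acts by $\alpha$. The map $\alpha^{-1}\varphi-1$ is bijective on $V\otimes A^{++}$. It is therefore surjective on $V\otimes A^-$ with kernel $\bU\otimes V$. Letting $1\in\Z$ act by $\alpha^{-1}\varphi$, we get a form of Herr's isomorphism \cite{He}:
\begin{equation}\label{herr}
H^i(\Gamma\times\Z,M(V))=H^i(G_p\times\Z,V\otimes A^-)=H^i(\Q_p,\bU\otimes V).
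\end{equation}

Given a weight $w'$, we let $B$ act on $D(V)$ and $M(V)$ as in \cite{Co}:
\[
n(b)=[\zeta]^b,\qquad \diag(a,1)=\sigma_a,\qquad t=\varphi,\qquad s(d)=w'(d)\sigma_{d^2}.
\]
The groups $\cB$ and $\cB_p$ act through their projections to $B$, and $M(V)$ is discrete.

\begin{lemma}\label{ext}
Let $M=M(V)$.
\begin{enumerate}
\item The operator $\tau-1$ is surjective and locally nilpotent on $M$, and $U_p$ is locally nilpotent on $M^{\cN_0}$.
\item Let $\cB'$ be $\cB$ or $\cB_p$, and let $\cG'$ be an extension of $\cB'$ by a profinite group $\Delta'$. If $V'$ is a discrete $R[\cB']$-module on which $\cN$ acts trivially, then
\[
\Ext^1_{R[\cG']}(M,V')=\Hom_{R[\cB']}(M,H^1(\Delta',V')).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\tau-1$ is multiplication by the topologically nilpotent unit $T$. This multiplication identifies $M^{\cN_0}$ with $D^{++}(V)/TD^{++}(V)$. It carries $U_p=\sum_{i=0}^{p-1}\tau^i\varphi$ to $\varphi$, and $\varphi^kx\to0$ for $x\in D^{++}(V)$. This proves (1).

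Let $I$ be an injective $R$-module with trivial action. By (1), the group $\Ext^j_{R[\cN_k]}(M,I)$ vanishes for $j\ne1$ and equals $\Hom_R(M^{\cN_k},I)$ for $j=1$. The restriction maps are dual to the traces $M^{\cN_k}\to M^{\cN_{k+1}}$. Under the maps $t^k$, these traces become $U_p$ acting on $M^{\cN_0}$, so their direct limit is zero. Both $\varprojlim$ and $\varprojlim^1$ of the $\Ext$ groups therefore vanish, and $\Ext^\bullet_{R[\cN]}(M,I)=0$.

Let $\cB^0\subset\cB'$ be the subgroup on which the determinant is a unit. Then $\cB^0/\cN$ is profinite, and $V'$ has a resolution by $\cB^0$-modules coinduced from such $\cN$-modules $I$. Shapiro's lemma gives $\Ext^\bullet_{R[\cB^0]}(M,V')=0$. The same then holds for $\cB'$, since $\cB'/\cB^0=\Z$. Now (2) follows from the Hochschild--Serre spectral sequence for $\Delta'$.
\end{proof}

Let $V_1,V_2$ be free over $R$, and write $D_i$, $D_i^{++}$, $M_i$ for their modules. Put $X=(M_1\otimes M_2)^{\cN_0}$. If $\tilde\xi\in M_1\otimes D_2$ lifts $\xi\in X$, then $(\tau-1)\tilde\xi$ lies in $M_1\otimes D_2^{++}$. Define $\pi(\xi)$ to be its image under the $\cN$-invariant pairing
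\[
M_1\otimes D_2^{++}\to M(V_1\otimes V_2),\qquad x\otimes y\mapsto x\cdot\sigma_{-1}(y).
\]

\begin{lemma}\label{pi}
The map $\pi$ carries $U_p$ to $\varphi$ and $\diag(a,1)$ to $a^{-1}\sigma_a$. It induces an isomorphism $X[U_p^{-1}]\simeq M(V_1\otimes V_2)$.
\end{lemma}

\begin{proof}
We have $(\tau-1)\sum_{i=0}^{p-1}\tau^it=t(\tau-1)$. When $a^{-1}$ is a positive integer we also have $(\tau-1)\sigma_a=\sigma_a\sum_{0\le i<1/a}\tau^i(\tau-1)$. Such $a$ are dense, so the first assertion follows.

On $M_1\otimes D_2$ the operator
\[
\tau-1=(\tau\otimes1)\bigl(1\otimes T+(1-\tau^{-1})\otimes1\bigr)
\]
is bijective, because the second factor is the sum of an invertible operator and a commuting locally nilpotent one. The snake lemma gives $X\simeq(M_1\otimes D_2^{++})/(\tau-1)$, with $U_p$ acting by $t$. Hence $X[U_p^{-1}]$ is the quotient of $M_1\otimes D_2^{++}$ by all $n(b)-1$ with $b\in\Z[1/p]$. The corresponding $[\zeta]^b$ generate a $T$-adically dense $R$-subalgebra of $O=R\otimes(A^+)^H$. After applying $1\otimes\sigma_{-1}$, this quotient is therefore $M_1\otimes_OD_2^{++}$.

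It remains to show that the multiplication $M_1\otimes_OD^{++}(V_2)\to M(V_1\otimes V_2)$ is bijective. This map makes sense for any finite $V_2$. Its source is right exact in $V_2$ and its target is exact, so by d\'evissage we may assume that $R$ is a field. The claim is then that $D_1^{++}\otimes_OD_2^{++}=D^{++}(V_1\otimes V_2)$. This can be checked after the faithfully flat extension to $R\otimes\mathcal O_{C^\flat}$. There $D^{++}(V)$ becomes $V\otimes\mathfrak m_{C^\flat}$ by almost purity, and $\mathfrak m_{C^\flat}^2=\mathfrak m_{C^\flat}$.
\end{proof}

\section{Generalised Kato classes}\label{s2}

\subsection{The Igusa tower and test vectors}
The ring $\cV_\infty/p$ is perfect, and $\cV_\infty$ is the ring of functions on the Igusa variety that classifies, in addition, a splitting $E[p^\infty]=\mu_{p^\infty}\times\Q_p/\Z_p$ (see \cite[\S4.3]{CS} and \cite{Ho1}). Letting $r\to\infty$ and taking the generic fibre over $C$ gives a connected affinoid perfectoid space $\cI$. It maps $\cB_p$-equivariantly to the compactification of $\tilde Y$. Define $\Delta_\cI\subset\Delta_{\cI,0}\subset\cG_\cI$ as for $\tilde Y$. Every $p$-covering of $\tilde Y$ is unramified at the cusps, so there is a homomorphism $\cG_\cI\to\cG$ above $\cB_p\to\cB$.

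Put $\bA=W_r(\mathcal O(\cI)^\flat)=\cV_\infty\hat\otimes A$, with Frobenius $\Phi=F\otimes\varphi$. Let $\bar\bA$ be the union of the corresponding rings for the finite $p$-coverings of $\cI$. A superscript $++$ denotes Witt vectors with topologically nilpotent entries, and a superscript $-$ denotes the quotient by them. Thus $\bA^-=\cV_\infty\otimes A^-$.

We let $\gamma\in\cG_\cI$ act on $\bar\bA$ by its geometric action composed with $\Phi^{v_p(\det\gamma)}$. Geometrically $t$ sends $q$ to $q^{1/p}$, so on $q$-expansions
\begin{equation}\label{action}
n(b)(xq^n)=[\zeta]^{bn}xq^n,\qquad t(xq^n)=\varphi(x)q^n,\qquad\sigma(xq^n)=\sigma(x)q^n.
\end{equation}
The $s(d)$ act through $\cV_\infty$. Tilting and Artin--Schreier--Witt theory give an exact sequence of discrete $\cG_\cI$-modules
\begin{equation}\label{AS}
0\to\Z/p^r\to\bar\bA^-\xrightarrow{\ \Phi-1\ }\bar\bA^-\to0.
\end{equation}
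By almost purity, $\bar\bA^-$ is $\Delta_\cI$-acyclic with invariants $\bA^-$. Hence the connecting map $\delta$ identifies $\bA^-/(\Phi-1)$ with $H^1(\Delta_\cI,\Z/p^r)$.

Let $\phi=\sum a_nq^n$ be a depleted form of weight $w'$, and let $V$ be a finite free $R$-module with an action of $G_S$. Integration against the measure $U\mapsto\phi_U$ on $\Z_p^\times$ defines
\[
K_\phi:D(V)\to V\otimes\bA,\qquad K_\phi(x)=\int\sigma_u(x)\,d\phi(u)=\sum a_n\sigma_n(x)q^n.
\]
This map is $\cB_p$-equivariant by \eqref{diamond} and \eqref{action}. It sends $D^{++}(V)$ into $V\otimes\bA^{++}$, so it induces $K_\phi:M(V)\to V\otimes\bA^-$.

\begin{definition}
Let $\g$ be a residually absolutely irreducible eigenform. A \emph{test vector} for $\g$ is a depleted form $\tg$ of the same weight, together with an $R[\cB]$-linear map
\[
\iota:M(V_\g^*)\to H^1(\Delta,V_\g^*)
\]
whose composite with restriction to $\Delta_\cI$ is $\delta\circ K_{\tg}$. For complete $R$, we require compatible maps $\iota$ over the finite quotients of $R$.
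\end{definition}

To produce test vectors we need the theorem of Colmez and Wang, which we transcribe in our conventions. Let $\hat H^1$ be the completed cohomology of modular curves, with all tame levels and all components. Let $\bT$ be a non-Eisenstein local factor of its Hecke algebra of tame level $N$. Let $\rho$ be the associated Galois representation over $\bT$, and $\rho^\vee$ its continuous $\Z_p$-dual. On the perfectoid open disc around the cusp $\infty$, Artin--Schreier--Witt theory represents a class by a series $\sum_{v_p(n)=0}c_nq^n$. This defines functionals $c_n$ with values in $W(C^\flat)/W(\mathcal O_{C^\flat})$. (Here $C$ is enlarged to a spherically complete field, which is harmless for us.)

\begin{theorem}[{\cite[Theorem 0.2, Remark 0.3 and \S0.2]{CW}}]\label{CW}
There is a $\bT[G_\Q\times\mathrm{GL}_2(\mathbf A_f)]$-linear isomorphism from $(\rho\otimes_\bT\Pi_p\otimes_\bT\Pi^p)[1/p]$ onto the part of $\hat H^1[1/p]$ attached to $\bT$. It is integral if the residual representation is not scalar on $G_p$.

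Here $\Pi^p$ is given by the local Langlands correspondence in families away from $p$, in its Kirillov model. The $p$-adic Langlands representation $\Pi_p$ contains
\[
(\rho^\vee\hat\otimes W(C^\flat))^H/(\rho^\vee\hat\otimes W(\mathcal O_{C^\flat}))^H
\]
as a subrepresentation for the mirabolic subgroup. The isomorphism identifies the Kirillov models of the two sides. In particular, for $x$ in this subrepresentation,
\[
c_1(v\otimes x\otimes y)=\langle y(1)v,x\rangle.
\]
\end{theorem}

Since the Kirillov maps are continuous and injective, the closed graph theorem shows that the isomorphism is continuous at each tame level.

\begin{proposition}\label{test}
Let $\g$ be a residually absolutely irreducible eigenform. After replacing $N$ by a multiple with the same prime factors, the form
\[
\tg=p^c\sum_{(n,Np)=1}a_n(\g)q^n
\]
is a test vector for $\g$. The new level and the integer $c\ge0$ depend only on $N$ and the residual representation. One can take $c=0$ unless the residual representation is scalar on $G_p$.
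\end{proposition}

\begin{proof}
Write $V_\g=\rho\otimes_\bT R$ and $V=V_\g^*$. Let $y\in\Pi^p$ be the normalised spherical vector away from $N$, and the characteristic function of $\Z_\ell^\times$ at each $\ell\mid N$. Increase $N$ so that $y$ has level $\Gamma_1(N)$. Choose $c$ so that $v\otimes x\mapsto p^c\,v\otimes x\otimes y$ takes integral values.

We have $V=\Hom_\bT(R^\vee,\rho^\vee/p^r)$, where $R^\vee$ is the Pontryagin dual. Reduce the preceding map modulo $p^r$, apply $\Hom_\bT(R^\vee,-)$, and restrict to the component $\tilde Y$. Since $D$ and $D^{++}$ are exact, this gives a map
\[
\iota:M(V)\to\Hom(V^\vee,H^1(\Delta,\Z/p^r))=H^1(\Delta,V),
\]
functorial in $R$, with $c_1(\iota x)=p^cx$. The Eichler--Shimura relation shows that the central $\Z_p^\times$ acts by the inverse of the weight of $\g$. Hence $\iota$ is $\cB$-equivariant.

Normalise the Hecke operators on $\hat H^1$ so that $T_\ell$ is the trace of arithmetic Frobenius on $\rho$ for $\ell\nmid Np$. Their action on the Tate curve gives $c_n=c_1\circ T_n\circ\diag(n,1)$ for $p\nmid n$, where the matrix acts at $p$. Since $T_\ell y=0$ for $\ell\mid N$, we get $c_n(\iota x)=a_n(\tg)\sigma_n(x)$. Thus all the $c_n$ vanish on $\res(\iota x)-\delta K_{\tg}(x)$.

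We claim that a class in $H^1(\Delta_\cI,V)$ killed by all the $c_n$ is fixed by $\cN$. Put $\Psi=U_p\otimes\varphi^{-1}$ on $V\otimes\cV\otimes A^-$. The operator $1-\Psi$ is surjective. Indeed, $U_p$ is locally finite; surjectivity is clear on its nilpotent part, and is Lang's theorem on its bijective part. Modulo $\Phi-1$, every element of $V\otimes\bA^-$ is equivalent to an element of $V\otimes\cV\otimes A^-$. It is therefore equivalent to some $b-\Psi b$, and hence to the depleted form $b-\Phi\Psi b$. The coefficients of this form, taken modulo $A^+$, are the $c_n$. If they vanish, the $q$-expansion principle places the form in $V\otimes\cV\otimes A^+/A^{++}$. By \eqref{action}, $\cN$ acts trivially there, which proves the claim.

The equivariant map $\res\circ\,\iota-\delta\circ K_{\tg}$ therefore kills $(\tau-1)M(V)=M(V)$.
\end{proof}

\begin{remark}
The same proof applies to other vectors $y$ of level $\Gamma_1(N)$. Translating $y$ shows that the forms $\tg(q^d)$, for $p\nmid d$, are test vectors. If $\g$ is a classical newform, then $\Pi^p$ specialises to the prime-to-$p$ part of its automorphic representation. In that case the depletion of each $\g(q^d)$ has a non-zero multiple that is a test vector.
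\end{remark}

\subsection{Galois cohomology classes}
Fix test vectors $(\tg,\iota_\g)$ and $(\tth,\iota_\h)$ for eigenforms $\g$ and $\h$ whose weight characters have product $w$. Put
\[
\bW=V_\g^*\otimes V_\h^*,\quad M_\g=M(V_\g^*),\quad M_\h=M(V_\h^*),\quad X=(M_\g\otimes M_\h)^{\cN_0}.
\]
By Lemma \ref{ext}, the map $\iota_\g$ defines an extension of $R[\cG]$-modules
\begin{equation}\label{Eg}
0\to V_\g^*\to E_\g\to M_\g\to0,
\end{equation}
unique up to unique isomorphism. Tensor it with $V_\h^*(1)$ and take $\Delta_0$-cohomology:
\begin{multline*}
M_\g^{\cN_0}\otimes V_\h^*(1)\to H^1(\Delta_0,\bW(1))\to H^1(\Delta_0,E_\g\otimes V_\h^*(1))\\
\to H^1(\Delta_0,M_\g\otimes V_\h^*(1))\to0.
\end{multline*}
Since $M_\g$ is $R$-flat and $\cN_0$-acyclic, restriction to $\Delta$ identifies the last term with $(M_\g\otimes H^1(\Delta,V_\h^*))^{\cN_0}(1)$. So $1\otimes\iota_\h$ maps $X(1)$ to this term. We write $\xi\mapsto b_\xi$ for this map, trivialising the Tate twist by $\zeta$.

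Now pull back along $\xi\mapsto b_\xi$ and invert $U_p$. The first term disappears by Lemma \ref{ext}(1), and Lemma \ref{pi} yields an exact sequence
\begin{equation}\label{E}
0\to\cH\otimes\bW\to\cE\to M(\bW)\to0.
\end{equation}
Let $\mathfrak G=G_S\times\Z_p^\times\times\Z$ act on it, with $d\in\Z_p^\times$ acting by $d^2w(d)^{-1}s(d)$ and $1\in\Z$ acting by $\alpha^{-1}U_p$. By Lemma \ref{pi}, the action on $M(\bW)$ is inflated from the one in \eqref{herr} along
\[
\mathfrak G\to\Gamma\times\Z,\qquad(\sigma,d,n)\mapsto(\sigma_{\varepsilon(\sigma)d^2},n).
\]

\begin{definition}\label{kappa}
The \emph{generalised Kato map} $\boldsymbol\kappa$ is the composite
\begin{multline*}
H^1(\Q_p,\bU\otimes\bW)=H^1(\Gamma\times\Z,M(\bW))\to H^1(\mathfrak G,M(\bW))
\xrightarrow{\ \partial\ }H^2(\mathfrak G,\cH\otimes\bW)\\
=H^2(G_S\times\Z,\cH_w\otimes\bW)\to H^1(G_S,V_\f(N)\otimes\bW).
\end{multline*}
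Here $\partial$ comes from \eqref{E}, and the second equality comes from $\Z_p^\times$-acyclicity. The last arrow is induced by the natural map $R\Gamma(\Z,P)[1]\to P_\Z$ to the coinvariants. Its sign is fixed in the proof of Theorem \ref{main1}.
\end{definition}

\subsection{Relation with diagonal cycles}
Let $\xi\in X(1)$ be fixed by $G_S$. Then $\pi(\xi)$ lies in $(\bW\otimes A^-)^{G_p}$. The connecting map for $\alpha^{-1}\varphi-1$ sends it to a class $z_\xi\in H^1(\Q_p,\bU\otimes\bW)$.

Let $\cG_0\subset\cG$ be the preimage of $B\cap\mathrm{GL}_2(\Z_p)$, so that $\cG_0/\Delta_0=G_S\times\Z_p^\times$. Twist its modules by $d^2w(d)^{-1}$ as above. Then $\xi$ is $\cG_0$-invariant, and we can form
\[
[E_\g]\cup[E_\h]\cup\xi\in H^2(\cG_0,\bW(1)).
\]

\begin{proposition}
The Hochschild--Serre map for $\Delta_0$, followed by projection to $\f$, sends this cup product to $\pm\boldsymbol\kappa(z_\xi)$.
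\end{proposition}

\begin{proof}
The class $[E_\h]\cup\xi$ restricts to $b_\xi$ on $\Delta_0$, and cup product with $[E_\g]$ is the connecting map of \eqref{Eg}. The image in question is therefore obtained from $\pi(\xi)$ by the connecting map of \eqref{E} for the group $G_S\times\Z_p^\times$. On the other hand, $z_\xi$ is the image of $\pm\pi(\xi)$ under the boundary map $H^i(Q,P)\to H^{i+1}(Q\times\Z,P)$, for $Q=\Gamma$. Such boundary maps commute with inflation and, up to sign, with $\partial$. Their composite with the map to $H^i(Q,P_\Z)$ is the natural projection, again up to sign.
\end{proof}

A cup product is the restriction of an exterior product to the diagonal. Thus $\boldsymbol\kappa(z_\xi)$ is a diagonal class, contracted in two of its three factors against $(\iota_\g\otimes\iota_\h)(\xi)$. Earlier constructions use tensors that are locally algebraic or built from $U_p$-eigenvectors. Lemma \ref{pi} supplies tensors when neither kind exists.

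\section{Restriction to the Igusa tower}\label{s3}

By \eqref{ezero} and \eqref{action}, the map $e:\bA^-\to e\cV\otimes A^-$ is invariant under $\tau$. Evaluation of cocycles at $\tau$ therefore defines
\[
\es:H^1(\Delta_{\cI,0},\bar\bA^-(1))=H^1(\cN_0,\bA^-(1))=\bA^-/(\tau-1)\xrightarrow{\ e\ }e\cV\otimes A^-.
\]

\begin{lemma}\label{es}
The map $\es$ is $G_p$-equivariant. It carries $s(d)$, $U_p$ and $\Phi$ to $d^{-2}s(d)$, $1\otimes\varphi$ and $U_p^{-1}\otimes\varphi$ respectively. On classes coming from $H^1(\Delta_0,\Z/p^r(1))$, it commutes with the Hecke and diamond operators away from $Np$.
\end{lemma}

\begin{proof}
Conjugation by $\sigma$ and by $s(d)$ raises $\tau$ to the powers $\varepsilon(\sigma)$ and $d^2$. This introduces the factors $\varepsilon(\sigma)^{-1}$ and $d^{-2}$, and the Tate twist cancels the first. Corestriction from $\cN_0^p$ to $\cN_0$ is the projection $\bA^-/(\tau^p-1)\to\bA^-/(\tau-1)$, so $U_p$ acts through $t=1\otimes\varphi$. The formula for $\Phi$ is the rule $eF=U_p^{-1}e$.

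The construction commutes with pull-back in the tame level, and such pull-backs are injective on $q$-expansions. At a deeper tame level, $T_\ell$ becomes a sum of pull-backs along isogenies of degree $\ell$. Each of these rescales $\cN_0$ by $\ell^{-1}$, which is the usual factor in the definition of $T_\ell$ on $\cV$.
\end{proof}

From now on we also write $\Phi$ for $U_p^{-1}\otimes\varphi$. Composing $\es$ with $\Z/p^r\to\bar\bA^-$ gives a map $\cH\to(e\cV\otimes A^-)^{\Phi=1}$. By the lemma, it induces an $R[G_p]$-linear map
\begin{equation}\label{ES}
\ES:V_\f(N)\to(\cM_\f\otimes A^-)^{\Phi=1}=\cM_\f\otimes\bU.
\end{equation}
This plays the role of Ohta's Eichler--Shimura map \cite{Oh}. We shall not need to compare the two.

Define a measure on $\Z_p^\times$, with values in $e\cV\otimes R$, by $\nu(U)=e(\tg_U\tth)$. For a discrete $R[\Gamma]$-module $P$, put
\[
\Theta:P\to e\cV\otimes P,\qquad\Theta(x)=\int\sigma_u(x)\,d\nu(u).
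\]
Abbreviate $K_{\tg}$ and $K_{\tth}$ to $K_\g$ and $K_\h$. Restricting $b_\xi$ to $\cI$ and applying $K_\g$ gives a class $K_\g(b_\xi)\in H^1(\Delta_{\cI,0},\bW\otimes\bar\bA^-(1))$. The next formula is the main step of the proof.

\begin{proposition}\label{key}
For every $\xi\in X$ we have $\es(K_\g(b_\xi))=\Theta(\pi(\xi))$.
\end{proposition}

\begin{proof}
Write $D_\g=D(V_\g^*)$ and $D_\h=D(V_\h^*)$. Lift $\xi$ to $\tilde\xi\in D_\g\otimes D_\h$, and write
\[
(\tau-1)\tilde\xi=\sum_ix_i'\otimes y_i'+\sum_jx_j\otimes y_j,\qquad x_i'\in D_\g^{++},\quad y_j\in D_\h^{++}.
\]
Then $\pi(\xi)=\sum_jx_j\,\sigma_{-1}(y_j)$.

Choose $\omega\in D_\g\otimes V_\h^*\otimes\bar\bA$ with $(\Phi-1)\omega=(1\otimes K_\h)\tilde\xi$, where $\Phi$ acts on the last factor. For $\gamma\in\Delta_{\cI,0}$, let $b(\gamma)$ be the image of $(\gamma-1)\omega$ in $M_\g\otimes V_\h^*\otimes\bar\bA^-$. Since $\xi$ is invariant, $b$ takes values in $M_\g\otimes V_\h^*$. By the definition of a test vector, $b$ represents $b_\xi$ on $\Delta_\cI$. It then does so on $\Delta_{\cI,0}$, because $H^1(\cN_0,M_\g\otimes V_\h^*)=0$.

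Let $m(x\otimes u)=K_\g(x)u$. The class $K_\g(b_\xi)$ is represented by
\[
c(\gamma)=K_\g(b(\gamma))-(\gamma-1)m(\omega)\in\bW\otimes\bar\bA^-.
\]
This cocycle vanishes on $\Delta_\cI$, so we must compute $e(c(\tau))$ for any lift of $\tau$.

Choose $u_i'$ with $(\Phi-1)u_i'=K_\h(y_i')$, and put
\[
u_j=-\sum_{k\ge0}\Phi^kK_\h(y_j)\in V_\h^*\otimes\bA^{++}.
\]
The element $(\tau-1)\omega-\sum x_i'\otimes u_i'-\sum x_j\otimes u_j$ is killed by $\Phi-1$. It therefore lies in $D_\g\otimes V_\h^*$, and it lifts $b(\tau)$. Hence
\[
c(\tau)=-\sum_iK_\g(x_i')u_i'-\sum_jK_\g(x_j)u_j.
\]
For every $J$ we have $u_i'=\sum_{k=1}^J\Phi^{-k}K_\h(y_i')+\Phi^{-J}u_i'$. As $J$ grows, the denominator of $\Phi^{-J}u_i'$ has valuation tending to zero. Since $K_\g(x_i')$ is topologically nilpotent, the product $K_\g(x_i')\Phi^{-J}u_i'$ lies in $\bW\otimes\bar\bA^{++}$ for large $J$. We obtain, in $\bW\otimes\bA^-$,
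\[
c(\tau)=\sum_j\sum_{k\ge0}K_\g(x_j)\,\Phi^kK_\h(y_j)-\sum_i\sum_{k=1}^JK_\g(x_i')\,\Phi^{-k}K_\h(y_i'),
\]
and only finitely many terms are non-zero.

Modulo $\bA^{++}$, a product $K_\g(x)\Phi^kK_\h(y)$ equals a finite Riemann sum
\[
\sum_{U,U'}\tg_U\,F^k(\tth_{U'})\otimes\sigma_u(x)\,\varphi^k\sigma_{u'}(y).
\]
Here $U\ni u$ and $U'\ni u'$ run over the unit classes modulo a large power of $p$. If $k\ne0$, all exponents of $\tg_UF^k(\tth_{U'})$ have valuation $\min(0,k)$, so $e$ kills the sum by \eqref{ezero}. If $k=0$, then \eqref{ezero} shows that only the terms with $U'=-U$ survive, and that $e(\tg_U\tth_{-U})=\nu(U)$. Therefore
\[
e(c(\tau))=\sum_j\int\sigma_u(x_j)\,\sigma_{-u}(y_j)\,d\nu(u)=\Theta(\pi(\xi)).\qedhere
\]
\end{proof}

\section{Triple product $p$-adic $L$-functions and the reciprocity law}\label{s4}

The ring $R$ is now any complete noetherian local ring with finite residue field of characteristic $p$. Put
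\[
\Xi=e(\tg\,\tth)=\nu(\Z_p^\times)\in\cM_w,
\]
and let $\Xi_\f$ be its image in $\cM_\f$. For an $R$-linear map $\lambda:\cM_\f\to R$, the \emph{triple product $p$-adic $L$-function} is
\[
\Lp=\Lp(\lambda,\tg,\tth)=\lambda(\Xi_\f).
\]
This is the construction of \cite{DR1,Hs} for Hida families and of \cite{Lo} for universal families. The customary power of $\theta=q\,d/dq$ has been absorbed into $\g$, and $\lambda$ is a dual test vector for $\f$ with its denominator cleared. We refer to those papers for the relation between $\Lp^2$ and central $L$-values, which is not used below.

\begin{theorem}\label{main1}
Let $\f$ be an ordinary eigenform over $R$. Let $\g$ and $\h$ be residually absolutely irreducible eigenforms over $R$ whose weight characters multiply to that of $\f$. For any test vectors $\tg,\tth$ and every $z\in H^1(\Q_p,\bU\otimes\bW)$,
\[
\ES\bigl(\res_p\boldsymbol\kappa(z)\bigr)=\Xi_\f\otimes z\qquad\text{in }H^1(\Q_p,\cM_\f\otimes\bU\otimes\bW).
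\]
\end{theorem}

\begin{proof}
We may assume that $R$ is finite. Tensor \eqref{AS} with $V_\g^*$ and pull it back along $K_\g$. This gives an extension of $M_\g$ by $V_\g^*$ whose class on $\Delta_\cI$ is $\delta\circ K_\g$. By Lemma \ref{ext}(2), it is isomorphic to \eqref{Eg} as an extension of $\cG_\cI$-modules. We thus get a morphism from \eqref{Eg} to $V_\g^*\otimes{}$\eqref{AS}, which is the identity on the left and $K_\g$ on the right.

Tensor this morphism with $V_\h^*(1)$, take cohomology, and apply $\es$. With $P=e\cV\otimes A^-\otimes\bW$, Proposition \ref{key} gives a commutative diagram
\[
\begin{CD}
0@>>>\cH\otimes\bW@>>>\cE@>>>M(\bW)@>>>0\\
@.@VV{\es}V@VVV@VV{\Theta}V@.\\
0@>>>P^{\Phi=1}@>>>P@>{\Phi-1}>>P@>>>0.
\end{CD}
\]
By Lemma \ref{es}, it is equivariant for $G_p\times\Z_p^\times\times\Z$. On the bottom row, $d$ acts by $w(d)^{-1}s(d)$ and $1\in\Z$ acts by $\alpha^{-1}(1\otimes\varphi)$. Lang's theorem shows that this row is exact, and that it remains exact on $\Z_p^\times$-invariants. In particular all its terms are $\Z_p^\times$-acyclic. The left side of the theorem is therefore obtained from
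\[
\Theta_*(z)\in H^1(G_p\times\Z,\cM_w\otimes A^-\otimes\bW)
\]
by projecting to $\cM_\f$, applying the connecting map of the bottom row, and passing to $\Z$-coinvariants.

We first show that $\Theta_*(z)=\Xi\otimes z$. By \eqref{diamond}, $w(d)^{-1}s(d)\nu(U)=\nu(d^{-2}U)$. So for every discrete $R[\Gamma\times\Z]$-module $Q$, the map $\Theta:Q\to e\cV\otimes Q$ intertwines $\sigma_{d^2}$ with $w(d)^{-1}s(d)$. Inflation followed by $\Theta$ is then a morphism of $\delta$-functors
\[
H^i(\Gamma\times\Z,Q)\to H^i(\Gamma\times\Z_p^\times\times\Z,e\cV\otimes Q)=H^i(\Gamma\times\Z,\cM_w\otimes Q).
\]
In degree zero it is $x\mapsto\nu(\Z_p^\times)\otimes x=\Xi\otimes x$. Its source is a universal $\delta$-functor, so the same formula holds in every degree. Taking $Q=M(\bW)$ gives the claim.

Finally, put $P_\f=\cM_\f\otimes A^-\otimes\bW$ and $P_0=P_\f^{\Phi=1}=\cM_\f\otimes\bU\otimes\bW$. On $P_\f$ the generator of $\Z$ acts as $\Phi$. The last two operations are thus induced by a morphism
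\[
P_0=R\Gamma(\Z,P_\f)\to R\Gamma(\Z,P_0)[1]\to P_0
\]
in the derived category of $G_p$-modules. Such a morphism is determined by its effect on $H^0$. There it sends $a=(\Phi-1)b$ to the value at $1\in\Z$ of the coboundary of $b$, which is $a$. So it is the identity, up to a sign that depends only on conventions. We choose the sign in Definition \ref{kappa} to make it $+1$.
\end{proof}

Now suppose that $\f$ is residually absolutely irreducible. Suppose also that there is an exact sequence of $R$-free $G_p$-modules
\begin{equation}\label{fil}
0\to V_\f^+\to V_\f\to V_\f^-\to0,\qquad V_\f^-\simeq\bU,\qquad\Hom_{R[G_p]}(V_\f^+,V_\f^-)=0.
\end{equation}
This is automatic when $\f$ is $p$-distinguished. The last condition also holds whenever $R$ is a domain and the two characters are distinct, as for a Hida family. Fix the isomorphism $V_\f^-\simeq\bU$, put $\bV=V_\f\otimes\bW$ and $\bV^-=V_\f^-\otimes\bW$, and let
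\[
\res_p^-:H^1(G_S,\bV)\to H^1(\Q_p,\bV^-)
\]
be the natural map. When the tame characters satisfy $\chi_\f=\chi_\g\chi_\h$, the representation $\bV$ is the Kummer self-dual twist of the triple product.

\begin{theorem}\label{main2}
Under these hypotheses, for every $\lambda$, $\tg$ and $\tth$ there is an $R$-linear map $\kappa:H^1(\Q_p,\bV^-)\to H^1(G_S,\bV)$, compatible with change of $R$, such that
\[
\res_p^-\kappa(z)=\Lp(\lambda,\tg,\tth)\cdot z\qquad\text{for all }z\in H^1(\Q_p,\bV^-).
\]
\end{theorem}

\begin{proof}
By the Eichler--Shimura relation and Chebotarev's theorem, $R[G_S]$ acts on $V_\f(N)$ through its Cayley--Hamilton quotient for $V_\f$. This quotient is $\mathrm{End}_R(V_\f)$ by \cite[Theorem 2.22]{Ch}. Hence $V_\f(N)=V_\f\otimes Q$ for an $R$-module $Q$ with trivial action. By \eqref{fil}, the map $\lambda\circ\ES:V_\f\otimes Q\to\bU$ kills $V_\f^+\otimes Q$. It is therefore the tensor product of the projection $V_\f\to V_\f^-$ with a functional $\mu:Q\to R$. Put $\kappa=\mu_*\circ\boldsymbol\kappa$ and apply $\lambda$ to Theorem \ref{main1}.
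\end{proof}

\begin{corollary}
In the setting of Theorem \ref{main2}, the following hold.
\begin{enumerate}
\item The cokernel of $\res_p^-$ is annihilated by $\Lp$.
\item If $R$ is a domain and $\Lp\ne0$, then the image of $\kappa$ has rank at least four. If $\Lp=0$, then the image lies in the Selmer group $\ker(\res_p^-)$.
\item Let $c\in H^1(G_S,\bV^\vee(1))$, where $\vee$ is the Pontryagin dual. Suppose that $c$ is locally trivial at the primes dividing $N$, and that $\res_pc$ comes from $c^+\in H^1(\Q_p,(\bV^-)^\vee(1))$. Then $\Lp\cdot c^+=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate. So is (2), because the local Euler characteristic formula shows that $H^1(\Q_p,\bV^-)$ has rank at least four. For (3), the sum of the local Tate pairings of $\kappa(z)$ and $c$ is zero. This gives $\langle z,\Lp\, c^+\rangle=0$ for every $z$, and local duality concludes the proof.
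\end{proof}

We end with the case of three Hida families. Let $\g$ be a twist by a variable power of $\theta$ of a depleted Hida family, and let $\h$ be a depleted Hida family. Then $V_\g^*$ and $V_\h^*$ have $G_p$-stable lines. Their tensor product with $V_\f^-$ is a line $\bV_\f^{\g\h}\subset\bV^-$, on whose cohomology the Perrin-Riou regulator $\mathcal L$ of \cite[\S5]{DR3} is defined. Take $z\in H^1(\Q_p,\bV_\f^{\g\h})$ with $\mathcal L(z)\ne0$. By Theorem \ref{main2}, the class $\res_p^-\kappa(z)$ is the image of $\Lp\cdot z$. Over the fraction field, the global class $\kappa(z)/\mathcal L(z)$ therefore has regulator $\Lp$, which is the form of the law in \cite[Theorem 5.1]{DR3}. We have not compared the normalisation of this class with that of the class constructed there.

\begin{thebibliography}{HKM}
\bibitem[BSV]{BSV} M. Bertolini, M. A. Seveso, R. Venerucci, \emph{Reciprocity laws for balanced diagonal classes}, Ast\'erisque 434 (2022).
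\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[Ch]{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[Co]{Co} P. Colmez, \emph{Repr\'esentations de $\mathrm{GL}_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem[CW]{CW} P. Colmez, S. Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson-Kato}, arXiv:2104.09200 (the revised version, containing the Kirillov model).
\bibitem[DR1]{DR1} H. Darmon, V. Rotger, \emph{Diagonal cycles and Euler systems I}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem[DR2]{DR2} H. Darmon, V. Rotger, \emph{Diagonal cycles and Euler systems II}, J. Amer. Math. Soc. 30 (2017).
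\bibitem[DR3]{DR3} H. Darmon, V. Rotger, \emph{$p$-adic families of diagonal cycles}, Ast\'erisque 434 (2022); arXiv:2207.01314.
\bibitem[Em]{Em} M. Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\mathrm{GL}_{2/\Q}$}, preprint (2011).
\bibitem[Fu]{Fu} T. Fukaya, \emph{Coleman power series for $K_2$ and $p$-adic zeta functions of modular forms}, Doc. Math., Extra Vol. Kato (2003).
\bibitem[Go]{Go} F. Gouv\^ea, \emph{Arithmetic of $p$-adic modular forms}, Lecture Notes in Math. 1304 (1988).
\bibitem[He]{He} L. Herr, \emph{Sur la cohomologie galoisienne des corps $p$-adiques}, Bull. Soc. Math. France 126 (1998).
\bibitem[Hi1]{Hi1} H. Hida, \emph{Iwasawa modules attached to congruences of cusp forms}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).
\bibitem[Hi2]{Hi2} H. Hida, \emph{Galois representations into $\mathrm{GL}_2(\Z_p[[X]])$ attached to ordinary cusp forms}, Invent. Math. 85 (1986).
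\bibitem[Ho1]{Ho1} S. Howe, \emph{A unipotent circle action on $p$-adic modular forms}, Trans. Amer. Math. Soc. Ser. B 7 (2020).
\bibitem[Ho2]{Ho2} S. Howe, \emph{The completed Kirillov model and local-global compatibility for functions on Igusa varieties}, arXiv:2506.24089.
\bibitem[Hs]{Hs} M.-L. Hsieh, \emph{Hida families and $p$-adic triple product $L$-functions}, Amer. J. Math. 143 (2021).
\bibitem[Hu]{Hu} T.-H. Huang, \emph{Triple product $p$-adic $L$-functions for finite slope families and a $p$-adic Gross--Zagier formula}, arXiv:2403.18620.
\bibitem[HKM]{HKM} T.-H. Huang, A. Kazi, L. Marannino, \emph{New perspectives on $p$-adic regulator formulae}, arXiv:2601.05406.
\bibitem[Lo]{Lo} D. Loeffler, \emph{$p$-adic $L$-functions in universal deformation families}, arXiv:2003.13738.
\bibitem[Ma]{Ma} L. Marannino, \emph{Explicit reciprocity laws for diagonal classes: higher level cases}, arXiv:2402.13648.
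\bibitem[Na]{Na} K. Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. 234 (2023).
\bibitem[Oh]{Oh} M. Ohta, \emph{On the $p$-adic Eichler--Shimura isomorphism for $\Lambda$-adic cusp forms}, J. Reine Angew. Math. 463 (1995).
\bibitem[Sc]{Sc} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).
\bibitem[SGA]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224 (1971).
\end{thebibliography}

\end{document}
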